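# Measure hyperbolic and non-Oka blow-ups of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct a measure hyperbolic projective manifold birational to an abelian variety. This disproves Kobayashi's conjecture that projective manifolds which are hyperbolic for the Kobayashi–Eisenman measure are of general type. We also construct a blow-up of an abelian threefold along disjoint smooth curves that is not dominable by $\mathbb C^3$. Hence, in every dimension $n\geq 3$, the Oka property of projective manifolds is not birationally invariant, and special manifolds need not be Oka.

## 1. Introduction

### The problems and what was known

The Kobayashi–Eisenman pseudovolume form of a complex $n$-manifold $X$ is
$$\Psi_X(\zeta)=\inf\{|\lambda|^2:\ \varphi:\mathbb B^n\to X\text{ holomorphic},\ \varphi_*(\lambda\,\partial_1\wedge\dots\wedge\partial_n|_0)=\zeta\}.$$
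If $X$ is projective of general type, then $\Psi_X>0$ on a dense Zariski open set (Griffiths, Kobayashi–Ochiai). That is, $X$ is *measure hyperbolic*.

**Kobayashi's conjecture** is the converse; see [De, Conj. 3.2] and [Dem, Conj. 4.6]. It holds for surfaces, by Green–Griffiths and Mori–Mukai, and for varieties covered by abelian varieties [V]. It is listed as open in the November 2026 account [E, Conj. 7.5] of the proof of the canonical ampleness conjecture. Yau defined a birationally invariant variant $\widetilde\Psi_X\le\Psi_X$ using meromorphic maps. Tsuji [T] remarked that he knew no example in which the two differ.

A related problem is whether **the Oka property of projective manifolds is birationally invariant** [LT]. The best previous results are as follows.

- Every surface bimeromorphic to a torus is dominable by $\mathbb C^2$ (Buzzard–Lu [BL, Cor. 4.3]).
- Rationally connected projective manifolds are Oka, and remain so when an algebraic subset of codimension two is removed (An–Du–Guo–Wang–Xie [A]). In [A, §10] it is conjectured that every projective manifold that is special in Campana's sense is Oka.
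- Blow-ups along noncompact centres can destroy the Oka property [K, S]. Blowing up a point of a non-projective torus can destroy Gromov ellipticity, but not the Oka property [At].
- Winkelmann [W] blew up an abelian threefold along a curve so that all nonconstant Brody curves lie in the exceptional divisor. This concerns only maps with bounded derivative.
- The Oka property is not closed in families of non-Kähler surfaces. Forstnerič and Lárusson [FL], who proved this, asked whether it is open.

### Results

Let $A=\mathbb C^n/\Lambda$ be an abelian variety. Consider a union
$$Z=(Y+a_1)\cup\dots\cup(Y+a_N)$$
of mutually transverse translates of a smooth connected subvariety $Y$ of codimension two. Let $\pi:X\to A$ be obtained by blowing up their strict transforms in turn. Then $X$ is smooth and projective, $\kappa(X)=0$, and $d\pi$ is singular exactly over $Z$.

Say that a holomorphic map $F$ from a domain in $\mathbb C^n$ to $A$ *evades* $Z$ if $\det DF=0$ on $F^{-1}(Z)$. Maps into $A\setminus Z$ evade $Z$, and so do maps that factor through $X$.

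**Theorem A.** *Let $n\ge4$. For almost every principally polarized abelian $n$-fold $A$ there are $Z$ as above and $C<\infty$ such that every $F:\mathbb B^n\to A$ evading $Z$ satisfies $|\det DF(0)|\le C$. Consequently*
$$\Psi_X\ge C^{-2}\,|\pi^*(dz_1\wedge\dots\wedge dz_n)|^2,$$
*and $X$ is measure hyperbolic of Kodaira dimension zero.*

**Theorem B.** *For almost every principally polarized abelian threefold $A$ there is a disjoint union $Z$ of smooth curves, as above, such that every $F:\mathbb C^3\to A$ evading $Z$ has $\det DF\equiv0$.*

Thus for every $n\ge3$ neither $X$ nor $A\setminus Z$ is dominable by $\mathbb C^n$, so neither is Oka. On the other hand, $A$ is Oka, and $X$ is special because $\kappa(X)=0$. By [BL], dimension three is the smallest in which a birational model of an abelian variety can fail to be dominable.

**Theorem C.** *For each $n\ge3$ there is a smooth family of projective $n$-folds over a ball in which the Oka fibres and the non-dominable fibres are both dense.*

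Theorem A gives $\widetilde\Psi_X=0\ne\Psi_X$ off the exceptional set. It does not affect the meromorphic variant of Kobayashi's conjecture stated in [V]. We also leave open the measure conjecture in dimension three.

### Method

Buzzard and Lu exploit characters of a torus that are constant along a complex line [BL, Lemma 4.2]. Such characters confine the line to a real subtorus, and this creates the gaps through which their shears push a dominating map.

We use this mechanism in the opposite direction. We count the characters that are *nearly* constant along a line, and show that there are too few of them to leave room around random translates of $Y$. The qualitative role of real subtori of dimension at least four already appears in [W]. Unavoidable sets go back to Rosay and Rudin [RR]. Dimension three is a borderline case, for which we also use subharmonic limits in the manner of Eremenko and Sodin.

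**Conventions.** Maps are lifted to $\mathbb C^n$, and $\tilde Z\subset\mathbb C^n$ is the preimage of $Z$. Put $\xi\cdot x=\sum\xi_ix_i$ and $\Lambda^*=\{\xi:\operatorname{Re}\xi\cdot\Lambda\subset\mathbb Z\}$. The number $\varepsilon>0$ is small in terms of $n$. Constants in $\lesssim$ may depend on $A,Z,\varepsilon$, while those in $O(\varepsilon)$ are absolute. Discs are written $\Delta(z,r)$.

## 2. Characters nearly constant along a line

For a real subspace $W\subset\mathbb C^n$ of dimension $r\in\{2,3\}$ and a unit vector $v$, put
$$\alpha(W,v)=\max_{|z|=1}\operatorname{dist}(zv,W),\qquad \alpha(W)=\min_v\alpha(W,v).$$
Call $W$ *rational* if $W\cap\Lambda$ spans it, and then let $V=V(W)$ be the covolume of $W\cap\Lambda$.

**Lemma 1.** *Let $n\ge3$. For almost every principally polarized $A$, all $\varepsilon>0$ and $r=2,3$, the rational $r$-planes satisfy:*

**(D1)** $\alpha(W)\gtrsim V^{-3/(4-r)-\varepsilon}$.

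**(D2)** *If $n=3$ and $M\ge1$, then $\#\{W:V\le M,\ \alpha(W)\le M^\varepsilon V^{-3/(4-r)}\}\lesssim M^{5\varepsilon}$.*

*Proof.* Write $\Lambda=g\mathbb Z[i]^n$, with $g$ in a compact subset of $\mathrm{Sp}(2n,\mathbb R)$. Then $g$ changes covolumes by bounded factors.

The real $r$-planes containing a complex line form a compact submanifold $\Sigma_r$ of the Grassmannian, of codimension $c_r=2(n+1-r)$, and $\operatorname{dist}(W,\Sigma_r)\lesssim\alpha(W)$. By Witt's theorem, $\Sigma_r$ lies in a single open orbit of the symplectic group, namely the planes on which the symplectic form has rank two. The maps $g\mapsto gW$ are submersions, uniformly for $W$ in compact subsets of this orbit. Hence
$$\operatorname{Haar}\{g:\alpha(gW)\le t\}\lesssim t^{c_r}\quad\text{uniformly in }W.$$

There are $O(M^{2n})$ rational $r$-planes with $V\le M$ [Sch]. Since $3c_r/(4-r)\ge2n$, Borel–Cantelli gives (D1). For $n=3$, the count in (D2) has mean $O(M^{4\varepsilon}\log 2M)$. Markov's inequality and Borel–Cantelli over dyadic $M$ give (D2). ∎

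Fix such an $A$. For a unit vector $v$ and $R,H\ge1$, let
$$\mathcal B(v,R,H)=\{\xi\in\Lambda^*:|\xi|\le H,\ |\xi\cdot v|\le1/R\}.$$

**Lemma 2.** *Let $R$ be large and $1\le H\le R^{1/2+\varepsilon}$. Suppose that the real span of $\mathcal B=\mathcal B(v,R,H)$ has dimension greater than $2n-4$. Put $Q=H^{4-2n}\#\mathcal B$.*

*(a) $Q\lesssim R^{2\varepsilon}(H^2/R)^{1/3}$, and $H>R^{1/(6n)}$.*

*(b) If $n=3$, then $Q\le R^{-\varepsilon}$ unless $[v]\in\mathcal E_R$. Here $\mathcal E_R\subset\mathbb P^2$ is independent of $H$ and is a union of $R^{O(\varepsilon)}$ sets of diameter at most $R^{-3/2+O(\varepsilon)}$.*

*Proof.* Consider the tube
$$\mathcal T=\{zv+y:\ |z|\le R/10,\ y\perp v,\ |y|\le1/(10H)\}.$$
Let $W$ be the span of $\Lambda\cap\mathcal T$, with dimension $r$ and covolume $V$. For $\xi\in\mathcal B$ and $\lambda\in\Lambda\cap\mathcal T$, the integer $\operatorname{Re}\xi\cdot\lambda$ has modulus at most $1/5$, so it vanishes. Hence $r\le3$.

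The function $1_{\mathcal T/2}*1_{\mathcal T/2}/\operatorname{vol}(\mathcal T/2)$ is at most $1_{\mathcal T}$. Its Fourier transform is nonnegative, and is $\gtrsim\operatorname{vol}\mathcal T$ on $\mathcal B$. Poisson summation gives
$$Q\lesssim H^2R^{-2}\,\#(\Lambda\cap\mathcal T).$$
If $r=0$, this proves the bounds on $Q$. Otherwise lattice points span the symmetric convex body $\mathcal T\cap W$, so $\#(\Lambda\cap\mathcal T)\lesssim\operatorname{vol}_r(\mathcal T\cap W)/V$.

If $r=1$, let $\alpha$ be the sine of the angle between $W$ and $\mathbb Cv$. Then
$$Q\lesssim \frac{H^2}{RV}\min\Big(1,\frac1{RH\alpha}\Big).\tag{1}$$
If $r=2,3$, put $\alpha=\alpha(W,v)$ and $V=b^{4-r}$. The singular values of the projection $W\to v^\perp$ include $\alpha$, and also $1$ if $r=3$. So $\operatorname{vol}_r(\mathcal T\cap W)\lesssim R\min(R,1/(H\alpha))H^{2-r}$, and
$$Q\lesssim\Big(\frac Hb\Big)^{4-r}\min\Big(1,\frac1{RH\alpha}\Big)\le\Big(\frac{H^2}{Rb^3\alpha}\Big)^{(4-r)/3}.\tag{2}$$
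Since $Q\ge H^{4-2n}$, we have $V\lesssim R^{2n}$. Thus (D1) gives $\alpha\gtrsim R^{-\varepsilon}b^{-3}$. The first assertion of (a) follows from (1) and (2). The second follows from the first and $Q\ge H^{4-2n}$.

For (b), suppose that $Q>R^{-\varepsilon}$. If $r=1$, then (1) gives $V\lesssim R^{3\varepsilon}$ and $\alpha\lesssim R^{-3/2+2\varepsilon}$. If $r=2,3$, then (2) and the lower bound on $\alpha$ give
$$R^{1/2-3\varepsilon}\lesssim b\lesssim R^{1/2+2\varepsilon},\qquad \alpha\lesssim R^{5\varepsilon}b^{-3}\lesssim R^{-3/2+14\varepsilon}.$$
In each case there are $R^{O(\varepsilon)}$ possible $W$; for $r=2,3$ this is (D2).

Finally, $W$ determines $[v]$ to within $O(\alpha)$. This is clear for $r=1$. For $r=2,3$, suppose that $v$ and $v'=sv+s'e$, with $e\perp v$ a unit vector, both satisfy $\alpha(W,\cdot)\le\alpha\le1/2$. The space $\mathbb Cv\oplus\mathbb Ce$ contains a unit vector orthogonal to $W$, so $\alpha(W,e)\ge1/2$. Also $|s'|\alpha(W,e)\le2\alpha$. Hence $|s'|\le4\alpha$. ∎

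## 3. Two oscillatory integral estimates

Fix a smooth probability density $\chi$ with compact support in $\Delta(0,1)$.

**Lemma 3.** *For a polynomial $\phi\in\mathbb C[t]$ of degree at most $d$ and $K,M\ge1$,*
$$\Big|\int\chi\, e^{2\pi i\operatorname{Re}\phi}\Big|^2\lesssim_{d,M}S+K^{-M},\qquad S=\operatorname{area}\{|t|\le3:|\phi'(t)|\le K\}.$$

*Proof.* Put $\tau^4=S+K^{-M}$. We may assume $\tau<1$. Let $\varrho(t)$ be the minimum of $1$ and the distance from $t$ to the zeros of $\phi'$. We claim that
$$\varrho(t)|\phi'(t)|>3^{-d}K\qquad\text{if }|t|\le1\text{ and }\varrho(t)\ge\tau.$$
Suppose not. If $\varrho=1$, factoring $\phi'$ gives $|\phi'|\le K$ on $\Delta(t,1)$. If $\varrho<1$ and $t_0$ is a nearest zero, factoring gives $|\phi'(z)|\le3^d|\phi'(t)||z-t_0|/\varrho$ on $\Delta(t_0,\varrho)$, so $|\phi'|\le K$ on $\Delta(t_0,\varrho^2)$. In both cases $S\ge\pi\tau^4$, which is absurd.

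Use smooth cutoffs at scale $\tau$ to remove the $\tau$-discs about the zeros. This changes the integral by $O(\tau^2)$. The remaining amplitude has $k$th derivatives $O(\varrho^{-k})$, and $|\partial^k(1/\phi')|\lesssim\varrho^{-k}/|\phi'|$. Each integration by parts using
$$\partial_te^{2\pi i\operatorname{Re}\phi}=\pi i\phi'e^{2\pi i\operatorname{Re}\phi}$$
therefore gains a factor $O(1/K)$. The integral is $O(\tau^2+K^{-M})$. ∎

We now choose $Y$. Let $\mathcal K$ be the compact space of triples $(v,\Pi,U)$, where $v\in\mathbb C^n$ is a unit vector, $\Pi$ is a complex 2-plane, and $U$ is a real $(2n-4)$-plane of covectors $\xi$.

**Lemma 4.** *There are a smooth connected $Y\subset A$ of codimension two, a number $\kappa>0$, a finite cover $\mathcal K=\bigcup\mathcal K_i$, and probability measures $\mu_i$ on $Y$ such that, for $(v,\Pi,U)\in\mathcal K_i$:*

1. *$TY$ makes an angle at least $\kappa$ with every line of $\Pi$ along $\operatorname{supp}\mu_i$ (it is "$\kappa$-transverse" to $\Pi$);*
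2. *$|\hat\mu_i(\xi)|\lesssim|\xi|^{-2n-2}$ for $0\ne\xi\in U\cap\Lambda^*$;*
3. *$|\hat\mu_i(\xi)|\lesssim|\xi|^{2-n}$ for $0\neq\xi\in\Lambda^*$ with $|\xi\cdot v|\le\kappa|\xi|$.*

*Proof.* Fix a triple. We seek a 2-jet of a codimension-two submanifold such that:

- its tangent space is complementary to $\Pi$ and does not contain $v$;
- its conormal plane meets $U$ only in $0$;
- its second fundamental form is nondegenerate in the conormal direction that annihilates $v$.

Every real subspace of codimension at least two meets some complex line trivially. Indeed, if $\xi_1,\xi_2$ are $\mathbb R$-independent, then $\operatorname{Im}\big((\xi_1\cdot x)\overline{(\xi_2\cdot x)}\big)\not\equiv0$. Applying this twice gives a complex 2-plane complementary to $U$. After a small perturbation the first condition also holds. We then choose the quadratic terms to satisfy the third.

These conditions are open. So finitely many jets suffice, the $i$th working on a compact set $\mathcal K_i$. Realize them at distinct points by two sections of a sufficiently ample line bundle. Perturb the sections so that their common zero set $Y$ is smooth; it is connected by Lefschetz.

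Let $c_i$ parametrize a small patch of $Y$ near the $i$th point, and let $\mu_i$ be a smooth probability measure compactly supported in that patch. For unit $\xi\in U$, the phase $\operatorname{Re}\xi\cdot c_i$ has no critical point. For unit $\xi$ with $\xi\cdot v=0$, its critical points are nondegenerate, and by compactness this persists for $|\xi\cdot v|\le\kappa$. Nonstationary and stationary phase in $2n-4$ real variables give 2 and 3, uniformly over these compact families of phases. ∎

By property 2, there is $C_0$ with
$$2\pi\sum_{\xi\in U\cap\Lambda^*}|\xi||\hat\mu_i(\xi)|\le C_0\qquad\text{for }(v,\Pi,U)\in\mathcal K_i.\tag{3}$$
Cover $A$ by open balls $O_1,\dots,O_m$ of diameter less than $1/(2C_0)$.

## 4. Random translates pass near every long curve

For an integer $L$, an *$L$-curve* is a holomorphic map $\gamma:\Delta(0,1)\to\mathbb C^n$ with
$$\sup|\gamma'|\le L^{1+\varepsilon},\qquad|\gamma'(0)|\ge L^{1-\varepsilon}.$$
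When $n=3$ we also require
$$\sup|\gamma'\wedge\gamma''|\le L^\varepsilon|\gamma'\wedge\gamma''(0)|,\qquad|\gamma'\wedge\gamma''(0)|\ge L^{1/2+C_1\varepsilon},\tag{4}$$
where $C_1$ is a large absolute constant chosen below. Put
$$w=L^{-2/5}\quad(n\ge4),\qquad w=L^{-1/2-\varepsilon}\quad(n=3).$$

**Proposition 5.** *Let $k\ge k_0(n,\varepsilon)$. For almost every $(a_j)\in O_1^k\times\dots\times O_m^k$, the following holds for all large $L$. For every $L$-curve $\gamma$ and every complex 2-plane $\Pi$, there are $|t|\le L^{-3\varepsilon}$ and a point of $\tilde Z$ within distance $w$ of $\gamma(t)$, at which a branch of $\tilde Z$ is $\kappa$-transverse to $\Pi$.*

*Proof.* **Step 1: discretization.** Translate $\gamma$ by a lattice vector so that $\gamma(0)$ is bounded. Truncate the Taylor series of $\gamma(L^{-3\varepsilon}t)$ at degree $d=\lceil2/\varepsilon\rceil$, and round the coefficients to $L^{-4}\mathbb Z[i]^n$. The resulting polynomial $p$ has $C^2$-error $O(L^{-4})$ on $|t|\le3$. At most $L^{M_0}$ polynomials arise, where $M_0=M_0(n,\varepsilon)$.

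Fix one of them and put $v(t)=p'(t)/|p'(t)|$. Cauchy's estimates give, for $|t|\le3$,
$$|p'(t)|\ge\tfrac12L^{1-4\varepsilon},\qquad|p'(t)-p'(0)|\lesssim L^{-\varepsilon}|p'(0)|.$$
Set $R=L^{1-5\varepsilon}$ and $\eta=\varepsilon/(12n)$. By Lemma 2(a), the set $\mathcal B(v(0),L^{\varepsilon/2},L^\eta)$ lies in a real $(2n-4)$-plane $U$, which we fix. Then
$$\xi\in\Lambda^*,\ \ |\xi|\le L^\eta,\ \ |\xi\cdot v(t)|\le2/R\quad\Longrightarrow\quad\xi\in U.\tag{5}$$

**Step 2: counting.** We claim that, for $1\le H\le L^\varepsilon/w$,
$$\int_{|t|\le3}\#\big(\mathcal B(v(t),R,H)\setminus U\big)\lesssim H^{2n-4}L^{-\eta}.\tag{6}$$

Suppose first that $\mathcal B=\mathcal B(v(t),R,H)$ spans a space $E\not\subset U$ of dimension at most $2n-4$. By (5), $H>L^\eta$. Cover the $H$-ball of $E$ by $O((H/L^\eta)^{2n-4})$ sets of diameter $L^\eta$. By (5), differences of points of $\mathcal B$ in one such set lie in $E\cap U$, which has dimension at most $2n-5$. Each set therefore contains $O(L^{\eta(2n-5)})$ points of $\mathcal B$. This gives the required bound.

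Now consider those $t$ for which the span has dimension greater than $2n-4$. If $n\ge4$, Lemma 2(a) gives $Q\le L^{-1/20}$, and (6) follows.

If $n=3$, apply Lemma 2 with $5\varepsilon$ in place of $\varepsilon$. It gives $Q\le L^{O(\varepsilon)}$ always, and $Q\le R^{-5\varepsilon}$ unless $[v(t)]\in\mathcal E_R$. By (4), $p'\wedge p''$ is constant up to relative error $o(1)$. Choose unitary coordinates with $p'(0)\in\mathbb Ce_1$ and $p''(0)\in\mathbb Ce_1+\mathbb Ce_2$. Then $(p_2'/p_1')'$ is constant up to relative error $o(1)$, and has modulus $\gtrsim L^{-3/2+(C_1-9)\varepsilon}$. Thus
$$\operatorname{dist}([v(t)],[v(t')])\gtrsim L^{-3/2+(C_1-9)\varepsilon}|t-t'|.$$
So $\{t:[v(t)]\in\mathcal E_R\}$ has area at most $L^{O(\varepsilon)-2C_1\varepsilon}$. This gives (6) once $C_1$ is large enough.

**Step 3: a second moment.** Fix $i$ such that $(v(0),\Pi,U)\in\mathcal K_i$ for some $\Pi$. Choose independently $t$ with density $\chi$, a point $y$ with law $\mu_i$, and a vector $z$ with a fixed smooth density supported in the ball of radius $1/2$.

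Let $\Phi$ be the density of $p(t)-y+wz$ with respect to Haar probability measure on $A$. If $\Phi(a)>0$, then $\operatorname{supp}\mu_i+a$ comes within $w/2$ of $p(\Delta(0,1))$ in $A$.

Write $\Phi=\Phi_0+\Phi_1$, where $\Phi_0$ contains the frequencies in $U$. The real function $\Phi_0$ has mean $1$ and is $C_0$-Lipschitz by (3). Hence $\Phi_0\ge1/2$ on some $O_l$.

In $\Phi_1$, the frequencies $|\xi|>L^\varepsilon/w$ contribute less than any power of $1/L$, because of the smoothing by $wz$. For the others, apply Lemma 3 with $\phi=\xi\cdot p$ and $K=L^\varepsilon/2$. This gives
$$\|\Phi_1\|_2^2\lesssim L^{-1}+\sum_{\xi\notin U,\ |\xi|\le L^\varepsilon/w}|\hat\mu_i(\xi)|^2\operatorname{area}\{|t|\le3:|\xi\cdot v(t)|\le1/R\}.$$
Every nonzero term has $|\xi\cdot v(0)|\le\kappa|\xi|$, so $|\hat\mu_i(\xi)|^2\lesssim|\xi|^{4-2n}$. Dyadic summation of (6) gives $\|\Phi_1\|_2^2\lesssim L^{-\eta}\log L$. By Chebyshev's inequality, a uniformly random $a\in O_l$ has $\Phi(a)=0$ with probability at most $L^{-\eta/2}$, for large $L$.

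**Step 4: all curves at once.** The probability that all $k$ points in $O_l$ fail, for some pair $(p,i)$, is $O(L^{M_0-k\eta/2})$. For large $k$ this is summable in $L$. Borel–Cantelli and Lemma 4(1) finish the proof. ∎

By Sard's theorem, the translates are also mutually transverse for almost every $(a_j)$. For $n=3$ they are then disjoint. Fix $Z$ with both properties.

## 5. Proof of Theorem A

Let $F$ evade $Z$. Put
$$G=DF,\qquad J=\det G,\qquad u=\log^+|G|,\qquad j=\log|J|.$$
Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $G$, so that $|G|=\sigma_1$. Let $P$ be the vector of all $2\times2$ minors of the matrix with columns $\partial_aF$ and $\partial_a\partial_bF$. It is needed only for $n=3$. Define
$$\Omega_\delta(x)=\log\frac1\delta+\sum_{\Theta\in\{G,\wedge^2G,J,P\}}\Big(\sup_{B(x,\delta)}\log|\Theta|-\log|\Theta(x)|\Big),\qquad0<\delta<1.$$

Set $\theta=\varepsilon/20$. Call $x$ *good* if $J(x)\ne0$, $\Omega_\delta(x)\le\theta u(x)$, and $L=\lceil\sigma_1(x)\rceil$ exceeds a large constant independent of $F$ and $\delta$. At all other points with $J\ne0$,
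$$u\lesssim1+\Omega_\delta.\tag{7}$$

At a good point, $\delta\ge L^{-\theta}$ and $|\Theta|\le L^\theta|\Theta(x)|$ on $B(x,\delta)$. Cauchy's estimates give
$$|D^2F(x)|\lesssim L^{1+2\theta},\qquad|\Theta-\Theta(x)|\lesssim L^{-\theta}|\Theta(x)|\ \text{ on }B(x,L^{-3\theta}).\tag{8}$$
Choose unitary coordinates in source and target with $G(x)=\operatorname{diag}(\sigma_1,\dots,\sigma_n)$. Let $\Pi$ be the span of the first two target axes.

**Lemma 6.** *Let $x$ be good and $|y-x|<L^{-3\theta}/2$. Every point at which a branch of $\tilde Z$ is $\kappa$-transverse to $\Pi$ has distance at least $\min(1,\sigma_2)L^{-4\theta}$ from $F(y)$.*

*Proof.* Restrict $F$ to the ball of radius $L^{-3\theta}/2$ about $y$ in the first two source variables. By (8), the map $(F_1,F_2)$ has Jacobian $(1+o(1))\sigma_1\sigma_2$ there, and its inverse differential has norm $O(1/\sigma_2)$. By lifting radial segments, it has an inverse branch on a ball about $(F_1,F_2)(y)$ of radius $r_0\asymp\min(1,\sigma_2)L^{-3\theta}$.

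So the image of the slice contains a graph $z''=g(z')$ over that ball, where $(z',z'')\in\mathbb C^2\times\mathbb C^{n-2}$. The entries of $Dg$ are quotients of minors, and are $o(1)$ by (8).

Suppose a transverse branch $s\mapsto(c_1(s),c_2(s))\in\mathbb C^2\times\mathbb C^{n-2}$ passes within $o(r_0)$ of $F(y)$ at $s=0$. The map $c_2-g\circ c_1$ is defined on a ball of radius $\asymp r_0$, and its value at $0$ is $o(r_0)$. Its differential is $Dc_2(0)+o(1)$, and $Dc_2(0)$ has bounded inverse by transversality. By the inverse function theorem it has a zero.

Thus $F$ meets $\tilde Z$ in $B(x,L^{-3\theta})$, where $J\ne0$ by (8). This contradicts evasion. ∎

Let $\langle\cdot\rangle_r$ denote the mean over $|x|=r$, and put $T(r)=\langle u\rangle_r$. The next lemma is a form of the lemma on the logarithmic derivative.

**Lemma 7.** *Suppose that $F$ is holomorphic near $\bar B(0,r')$, that $|J(0)|\ge1$, and that $1/2\le r<r'$. Put $\Xi=2+r'+T(r')+1/(r'-r)$. Then $\langle\Omega_\delta\rangle_r\lesssim_n\log\Xi$ for a suitable $\delta$.*

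*Proof.* Let $\psi=\log|\Theta|$, so that $\psi(0)\ge0$. The Poisson and Cauchy estimates give $\psi\le M=\Xi^{O(1)}$ on $B(0,(r+r')/2)$.

Take $\delta=\tau^2$ with $\tau$ small. For $|y-x|\le\delta$, the submean inequality on $B(y,\tau+\delta)\supset B(x,\tau)$ bounds $\psi(y)-M$ by $(1+\tau)^{-2n}$ times the mean of $\psi-M$ over $B(x,\tau)$. Averaging over $x$ gives
$$\Big\langle\sup_{B(x,\delta)}\psi-\psi(x)\Big\rangle_r\le\langle\psi\rangle_{r+\tau}-\langle\psi\rangle_r+2n\tau M.$$
The spherical means are convex in $\log r$ and lie in $[0,M]$. So the right side is at most $\tau\,\Xi^{O(1)}$. Take $\tau$ to be a large negative power of $\Xi$. ∎

*Proof of Theorem A.* Let $n\ge4$ and let $x$ be good. Then $\gamma(t)=F(x+L^{-3\theta}te_1)$ is an $L$-curve. Proposition 5 and Lemma 6 give
$$\sigma_2\le L^{-2/5+4\theta}\le L^{-3/8}.$$
Therefore $|J(x)|\le\sigma_1\sigma_2^{n-1}\le L^{-1/8}$. At the remaining points use (7) and $j\le nu$. Altogether,
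$$j+u/8\lesssim1+\Omega_\delta\qquad\text{wherever }J\ne0.$$

We may assume that $F$ is holomorphic near the closed unit ball and that $|J(0)|\ge1$. Since $j$ is plurisubharmonic, Lemma 7 gives
$$j(0)+\tfrac18T(r)\lesssim\log\Big(3+T(r')+\frac1{r'-r}\Big),\qquad\tfrac12\le r<r'\le1.\tag{9}$$

Let $(1-r)T(r)$ attain its maximum $S$ on $[1/2,1]$ at $r$, and suppose that $S\ge1$. With $r'=(1+r)/2$, both $T(r')$ and $1/(r'-r)$ are at most $2T(r)$. So (9) bounds $T(r)$, and hence $S$, independently of $F$. Now (9) with $r=1/2$ and $r'=3/4$ bounds $j(0)$.

The bound on $\Psi_X$ follows by taking $F=\pi\circ\varphi$. ∎

## 6. Dimension three: a differential inequality

Let $n=3$. Choose $Z$ so that Proposition 5 holds for both $\varepsilon$ and $\varepsilon^2$. The absolute constant $\varepsilon$ is fixed at the end of §7. Define
$$D=|j|+\big(\log|P|-u/2\big)^+.$$

**Proposition 8.** *If $F$ evades $Z$ and satisfies the hypotheses of Lemma 7, then*
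$$\langle D\rangle_r\le O(\varepsilon)\,T(r)+C\log\Xi.$$

*Proof.* We first show that at a good point $x$,
$$|J(x)|\ge L^{-\theta}\quad\Longrightarrow\quad|P(x)|\le L^{1/2+(C_1+1)\varepsilon}.\tag{10}$$
With derivatives evaluated at $x$, let
$$S=\max_{|e-e_1|\le1/2,\ |e'|\le1}\big|Ge\wedge(D^2F(e,e)+2Ge')\big|.$$
Taking $e=e_1$ and $e'\in\{0,e_2\}$ shows that $S\ge\sigma_1\sigma_2$.

Let $\mathrm{pr}$ be the projection to the last two target coordinates. By (8),
$$\sigma_1|\mathrm{pr}\,D^2F(e,e)|\lesssim S+\sigma_2L^{1+2\theta}\lesssim L^{2\theta}S\qquad(|e-e_1|\le1/2).$$
The same bound then holds for the norm of the quadratic map $\sigma_1\,\mathrm{pr}\,D^2F$. Every minor in $P$ involves one of the last two rows, so $|P(x)|\lesssim L^{4\theta}S$.

Choose $e,e'$ attaining $S$, put $\rho=L^{-3\theta}/3$, and set
$$\gamma(t)=F(x+\rho te+\rho^2t^2e').$$
By (8),
$$\sup|\gamma'|\asymp|\gamma'(0)|\asymp\rho L,\qquad|\gamma'\wedge\gamma''(0)|=\rho^3S,\qquad\sup|\gamma'\wedge\gamma''|\lesssim\rho^3|P(x)|.$$
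If the conclusion of (10) fails, then $\gamma$ is an $L$-curve. Proposition 5 and Lemma 6 then give $\sigma_2\le L^{-1/2-16\theta}$. This contradicts $\sigma_1\sigma_2^2\ge|J|\ge L^{-\theta}$, and (10) is proved.

We have $|J|\le|P|^2/\sigma_1$ and $j\le3u$. So (10) and (7), used with $\varepsilon^2$, give
$$j^+\le O(\varepsilon^2)u+C(1+\Omega_\delta).$$
Cauchy's estimate gives $\log|P|\le2u+C(1+\Omega_\delta)$ everywhere. Use (10) with $\varepsilon$ at good points where $j\ge-\theta u$. Where $j<-\theta u$, use $u\le20j^-/\varepsilon$. At the remaining points use (7). This yields
$$(\log|P|-u/2)^+\le O(\varepsilon)u+\frac{30}{\varepsilon}j^-+C(1+\Omega_\delta).$$
Finally, $\langle j^-\rangle_r\le\langle j^+\rangle_r$ because $j(0)\ge0$. Integrate and apply Lemma 7. ∎

## 7. Dimension three: proof of Theorem B

We show that Proposition 8 is impossible for a transcendental entire map when $\varepsilon$ is small. Write $m(f;z,r)$ for the mean of $f$ on $\partial\Delta(z,r)$. We use two standard facts.

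- A sequence of subharmonic functions bounded in $L^1_{\rm loc}$ has a subsequence converging in $W^{1,1}_{\rm loc}$ to a subharmonic function. Its circle means converge, and its pointwise upper limit is at most the limit function [H, §3.2].
- (Denjoy–Carleman–Ahlfors.) There are no three nonzero nonnegative subharmonic functions on $\mathbb C$, of growth $O(|z|)$, with pairwise disjoint positivity sets [Ha, Ch. 8].

In Lemma 9, $u$ denotes a continuous function on a plane domain. Define
$$\ell(z,y)=\sup_{\text{paths from }z\text{ to }y}\ \min u,\qquad\psi_y=u-\ell(\cdot,y)\ge0.$$
The function $\ell$ is continuous, and $\ell(z,y)\ge\min(\ell(z,z'),\ell(z',y))$.

**Lemma 9.** *Let $u$ be continuous and subharmonic. Suppose that, for all $y$ and whenever the closed discs involved lie in the domain,*
$$m(u;z,r)-u(z)\le\tfrac32\,m(\psi_y;z,r),\tag{11}$$
$$\operatorname*{osc}_{\Delta(z,r)}u\le C\Big(\max_{\bar\Delta(z,10r)}u-\max_{\bar\Delta(z,r)}u\Big).\tag{12}$$
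*Then $u$ is harmonic.*

By the three circles theorem, (12) gives a uniform modulus of continuity for locally bounded families of subharmonic functions.

*Proof.* **Step 1: functions on $\mathbb C$ with $|u|=O(1+|z|)$.** Here only (11) is needed.

If always $\ell(z,y)=\min(u(z),u(y))$, choose $y$ maximizing $u$ on the circle. Then (11) shows that $u$ is harmonic.

Otherwise there are $y_1,y_2$ with $c=\ell(y_1,y_2)<\min_i u(y_i)$. They lie in distinct components of $\{u>c\}$. By Liouville's theorem $u$ is unbounded on each component, so we may move the $y_i$ within them to make $u(y_i)$ arbitrarily large.

If $u(z)\le\min_i u(y_i)$, then $\ell(z,y_i)=u(z)$ for some $i$. If not, choose $b$ with $\max_i\ell(z,y_i)<b<u(z)$. The component of $\{u>b\}$ containing $z$ and the two components of $\{u>\max(b,c)\}$ containing the $y_i$ would contradict Denjoy–Carleman–Ahlfors.

Hence $\psi_{y_1}+\psi_{y_2}\le(u-c)^+$ at such points. Adding two instances of (11) gives, for every disc,
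$$m(u;z,r)-u(z)\le\tfrac34\,m((u-c)^+;z,r).$$
So $u$ is harmonic on $\{u<c\}$, and $(c-u)^+$ is subharmonic. By Denjoy–Carleman–Ahlfors again, $(c-u)^+=0$. Then $m(u-c;z,r)\le4(u(z)-c)$ for all $r$, so $u$ is constant. This is a contradiction.

**Step 2: a contact point.** Now suppose that a general $u$ is not harmonic. Comparison with a Poisson integral gives a quadratic polynomial $q$, with positive Laplacian and nondegenerate Hessian, such that $u-q$ has a strict local minimum. Normalize this point to be $0$, with $u(0)=q(0)=0$.

We may arrange that $\nabla q(0)\ne0$, by a standard device from viscosity theory. If $\nabla q(0)=0$, minimize $u-q(\cdot-y)$ over a fixed small disc, for $y$ near $0$. The minimum is interior. If it is attained away from $y$, we obtain a contact point with nonzero gradient. If it is always attained at $y$, then $|u(z)-u(y)|\lesssim|z-y|^2$ near $0$. Then $u$ is constant there, contradicting $u\ge q$.

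Thus, near $0$,
$$u\ge q_0+c|z|^2,\qquad c>0,\quad q_0\text{ harmonic},\quad u(0)=q_0(0)=0,\quad\nabla q_0(0)\ne0.$$
Put $m(r)=m(u;0,r)\ge cr^2$. The Poisson estimate gives $0\le u-q_0\le3m(2r)$ on $\Delta(0,r)$.

**Step 3: $m(r)=o(r)$.** Otherwise we can choose $r_k\to0$ such that $m(r_k)/r_k\gtrsim1$ and $m(r_k)/r_k\gtrsim m(r)/r$ for all small $r\ge r_k$. The functions $u(r_kz)/m(r_k)$ are $O(1+|z|)$ on expanding discs. By (12), a subsequence converges locally uniformly.

The limit satisfies (11), because $\ell$ is lower semicontinuous under such limits. It vanishes at $0$ and has mean $1$ on the unit circle. This contradicts Step 1.

**Step 4.** Use $q_0$ as the real part of a local conformal coordinate, and fix a nearby $y$ with $q_0(y)>0$. Straight segments in this coordinate show that $\ell(z,y)\ge q_0(z)$ for $z$ near $0$.

Let $|z|=r$ and $\psi_y(z)>0$. Put $b=\ell(z,y)$ and $\beta=3m(4r)$, and let $O$ be the component of $\{u>b\}$ containing $z$. On $O$ we have $\ell(\cdot,y)=b$. Hence
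$$q_0\le b<u\le q_0+\beta\qquad\text{on }O\cap\Delta(0,2r).$$
This set has area $O(\beta r)$. The submean inequality for $(u-b)1_O$ on $\Delta(z,r)$ gives $\psi_y(z)\lesssim\beta^2/r$.

By (11) and Step 3, $m(r)\lesssim m(4r)^2/r=o(m(4r))$. Iterating contradicts $m(r)\ge cr^2$. ∎

**Lemma 10.** *Let $G$ be a holomorphic $3\times3$ matrix function near $\bar\Delta(0,2)$, with $J=\det G$ and $J(0)\ne0$. Let $P$ be the vector of $2\times2$ minors of $(G,G')$, and put*
$$g=\log^+|G|,\qquad D=\big|\log|J|\big|+(\log|P|-g/2)^+.$$
*Bars denote area means over $\Delta(0,2)$. For each $\eta>0$ there is $C_\eta$, independent of $G$, such that*
$$m(g;0,1)\le g(0)+D(0)+\eta\,\bar g+C_\eta(\bar D+1).$$

*Proof.* Suppose that $G_k$ violates this with $C_\eta=k$. Put $T_k=\bar g_k\ge\frac34m(g_k;0,1)$. Then $T_k\to\infty$ and $\bar D_k=o(T_k)$. Along a subsequence, in $L^1_{\rm loc}$,
$$g_k/T_k\to u\ge0,\qquad p_k:=\log^+|P_k|/T_k\to p\le u/2,\qquad\log|J_k|/T_k\to0,$$
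with $u,p$ subharmonic. Since $|J_k|\le|G_k|^3$, also $\log|G_k|/T_k\to u$.

Averaging over unit vectors gives $e_k$ such that $\log(|G_k|/|G_ke_k|)$ has bounded area mean. Put $f_k=G_ke_k$. Then $u_k:=\log|f_k|/T_k\to u$.

By $W^{1,1}_{\rm loc}$ convergence we may assume that $u_k,p_k$ converge uniformly on compact segments of almost every horizontal and vertical line. For a given centre, a further subsequence does the same on almost every circle. Call these segments and circles *admissible*. The uniform limits agree with $u,p$ almost everywhere on them.

*An auxiliary function.* Fix $y$ on an admissible arc and put
$$h_k=\frac1{T_k}\log\Big|\operatorname{adj}(G_k)\frac{f_k(y)}{|f_k(y)|}\Big|.$$
These functions are subharmonic and locally uniformly bounded above. Also
$$h_k\ge(\log|J_k|-\log|G_k|)/T_k.\tag{13}$$
Comparing circle means with means over small concentric discs gives
$$\liminf_k m(h_k;z,r)\ge-u(z).\tag{14}$$

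Suppose that $z$ is joined to $y$ by finitely many admissible arcs on which $u\ge c$ almost everywhere. Since $|f_k\wedge f_k'|\lesssim|P_k|$, the projective distance from $[f_k(z)]$ to $[f_k(y)]$ is at most
$$\int\frac{|f_k\wedge f_k'|}{|f_k|^2}\le e^{(-3c/2+o(1))T_k}.$$
Moreover, $\operatorname{adj}(G_k)f_k=J_ke_k$ and $|\operatorname{adj}G_k|\lesssim|P_k|$. Writing $\tilde u(z)=\lim u_k(z)\ge c$, we obtain
$$\limsup_k h_k(z)\le\max\big(-\tilde u(z),\ \tfrac12\tilde u(z)-\tfrac32c\big)=\tfrac12\tilde u(z)-\tfrac32c.\tag{15}$$

*Verification of (12).* For an admissible circle centred at $z$, (14), (15) and Fatou's lemma give
$$u(z)\ge\tfrac32\operatorname{ess\,inf}u-\tfrac12\operatorname{ess\,sup}u,\tag{16}$$
where the extrema are taken on the circle.

Let $M=\max_{\bar\Delta(z_0,10r)}u$ and $\beta=M-\max_{\bar\Delta(z_0,r)}u$. The nonnegative superharmonic function $M-u$ has mean $O(\beta)$ on $\Delta(z_0,8r)$. By the Riesz decomposition, $r|\nabla u|$ has mean $O(\beta)$ on $\Delta(z_0,4r)$. So every $z\in\Delta(z_0,r)$ is the centre of an admissible circle, of radius between $r$ and $2r$, on which $u=M-O(\beta)$. Now (16) gives (12). In particular, $u$ is continuous.

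*Verification of (11).* Let $y,z$ lie on admissible lines, and let $c<\ell(z,y)$. Then $y$ and $z$ can be joined by admissible segments in the open set $\{u>c\}$. So (15) gives $\limsup h_k\le-u+\frac32\psi_y$ almost everywhere on any circle. With (14), this proves (11) for a dense set of $y$, and hence for all $y$.

By Lemma 9, $u$ is harmonic. Therefore $m(g_k;0,1)/T_k\to u(0)$.

Finally, apply (13) at $0$, the inequality $h_k(0)\le m(h_k;0,r)$, and (15) with $y\in\Delta(0,r)$. Letting $r\to0$ gives
$$\liminf_k\,(g_k(0)+D_k(0))/T_k\ge u(0).$$
The assumed violation now yields $u(0)\ge u(0)+\eta$, a contradiction. ∎

*Proof of Theorem B.* Suppose that an entire $F$ evades $Z$ and has $J\not\equiv0$. Precomposition preserves evasion. After precomposing with the coordinatewise exponential and an affine map, we may assume that $G=DF$ is not polynomial and that $|J(0)|\ge1$. Then $t(s)=T(e^s)$ is convex and increasing, and $t(s)/s\to\infty$.

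For large $k$, define $s_k$ by $t(s_k)=6^k$, and put $d_k=s_{k+1}-s_k$. Convexity gives $d_{k+1}\le6d_k$. There are infinitely many $k$ with
$$d_k\ge2^{-k},\qquad d_{k+1}+\dots+d_{k+6}\ge5d_k.$$
Otherwise $d_{k+1}+\dots+d_{k+6}\le5d_k+6^72^{-k}$ for all large $k$. Summing would give $\sum d_k<\infty$, whereas $s_k\to\infty$.

For such $k$ put $s=s_k$, $h=2d_k$ and $T_*=t(s+3h)$. Then
$$t(s+h/2)=6t(s),\qquad T_*\le6^7t(s),\qquad1/h\le T_*,\qquad s+3h=o(T_*).$$
Proposition 8 with $r'=e^{s+3h}$ gives
$$\langle D\rangle_r\le(O(\varepsilon)+o(1))T_*\qquad\text{uniformly for }r\le e^{s+2h}.$$
For $r\le1/2$ this holds because the means are bounded.

Apply Lemma 10 to $z\mapsto G(e^{hz}x)$, for almost every $x$ with $|x|=e^s$. By the chain rule, its function $D$ is at most $D(e^{hz}x)+o(T_*)$. Averaging over $x$ gives
$$\frac1{2\pi}\int_0^{2\pi}t(s+h\cos\vartheta)\,d\vartheta\le t(s)+\big(\eta+(1+C_\eta)O(\varepsilon)+o(1)\big)T_*.$$
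The left side is at least $\frac13t(s+h/2)=2t(s)$. Take $\eta=6^{-8}$, and fix $\varepsilon$ so small that $(1+C_\eta)O(\varepsilon)\le6^{-8}$. This choice is independent of $A$, $Z$ and $F$. We obtain $t(s)\le(\frac13+o(1))t(s)$, a contradiction. ∎

## 8. Proof of Theorem C

Lemma 4 does not use (D1) or (D2). Construct $Y$ on any principally polarized abelian variety, using sections of a high power of the polarization. Theta functions extend these sections to nearby period matrices $\tau$.

The conditions in Lemma 4 are open, and the bound (3) is locally uniform in $\tau$. So the same balls $O_l$ and the same $k$ work for all nearby $\tau$. Mutual transversality is also open. We therefore obtain a smooth family of projective manifolds $X_{\tau,a}$ over a small ball of parameters $(\tau,a)$.

For almost every $\tau$, the preceding sections apply to almost every $a$. Hence the non-dominable fibres are dense.

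Period matrices with entries in $\mathbb Q(i)$ are also dense. For these, $A$ contains elliptic curves $E_1,\dots,E_n$ with independent tangent vectors $e_1,\dots,e_n$. Each $Z+E_i$ is a proper subvariety of $A$.

Let $x\in\mathbb C^n$ lie over the complement of these subvarieties. By Cartan's theorem there is an entire function $h_i$ on $\mathbb C^n/\mathbb Ce_i$ that vanishes on the image of $\tilde Z$ but not at the image of $x$. As in [BL], we use shears with prescribed zeros:
$$\phi_i^t(z)=z+t\,h_i(z)e_i.$$
They fix $\tilde Z$ pointwise and therefore preserve its complement. The map
$$(t_1,\dots,t_n)\mapsto\phi_1^{t_1}\circ\dots\circ\phi_n^{t_n}(x)$$
dominates $A\setminus Z$ at the image of $x$.

So $X_{\tau,a}$ is dominable at every point of a dense Zariski open set. By [A, Theorems 1.8–1.9], a connected complex manifold that is dominable at every point outside a proper analytic subset is Oka. Hence the Oka fibres are dense. This is the only step of the paper that relies on [A]. ∎

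## References

[A] S. An, Y.-H. Du, B. Guo, P.-C. Wang, S.-Y. Xie, *A local approximation characterization of Oka manifolds*, arXiv:2610.10475.

[At] *Atiyah classes and ellipticity of Oka manifolds*, arXiv:2610.12175.

[BL] G. Buzzard, S. Lu, *Algebraic surfaces holomorphically dominable by $\mathbb C^2$*, Invent. Math. 139 (2000).

[De] T. Dedieu, *Intrinsic pseudo-volume forms for logarithmic pairs*, arXiv:0804.4811.

[Dem] J.-P. Demailly, *Recent results on the Kobayashi and Green–Griffiths–Lang conjectures*, Jpn. J. Math. 15 (2020).

[E] *An exposition of Kobayashi's canonical ampleness conjecture*, arXiv:2611.35597.

[FL] F. Forstnerič, F. Lárusson, *Holomorphic flexibility properties of compact complex surfaces*, IMRN 2014.

[H] L. Hörmander, *Notions of Convexity*, Birkhäuser, 1994.

[Ha] W. K. Hayman, *Subharmonic Functions*, Vol. 2, Academic Press, 1989.

[K] Y. Kusakabe, *Elliptic characterization and localization of Oka manifolds*, Indiana Univ. Math. J. 70 (2021).

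[LT] F. Lárusson, T. T. Truong, *Algebraic subellipticity and dominability of blow-ups of affine spaces*, Doc. Math. 22 (2017).

[RR] J.-P. Rosay, W. Rudin, *Holomorphic maps from $\mathbb C^n$ to $\mathbb C^n$*, Trans. Amer. Math. Soc. 310 (1988).

[S] *Some examples and counterexamples in Oka theory*, arXiv:2608.24653.

[Sch] W. M. Schmidt, *Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height*, Duke Math. J. 35 (1968).

[T] H. Tsuji, *Generalized Bergmann metrics and invariance of plurigenera*, arXiv:math/9604228.

[V] C. Voisin, *Intrinsic pseudovolume forms and K-correspondences*, arXiv:math/0212110.

[W] J. Winkelmann, *A projective manifold where Brody and entire curves behave very differently*, arXiv:math/0511142.
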